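\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}

\begin{document}
\title[Minimal hypersurfaces of bounded area]{Integral curvature estimates for minimal hypersurfaces of bounded area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the second fundamental form of a minimal hypersurface in Euclidean space is locally bounded in weak $L^1$ in terms of the area alone. The estimate holds in every dimension, for every stationary integral varifold of codimension one, and its exponent is optimal. The proof resembles a quantitative stratification argument in which the monotone density is replaced by a finite measure built from the Newtonian potential of the hypersurface.
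\end{abstract}
\maketitle

\section{Introduction}

This paper concerns minimal hypersurfaces of the ball $B_2\subset\R^{m+1}$, $m\ge2$, about which nothing is known except an area bound. We allow singularities and multiplicity, so we consider a stationary integral $m$-varifold $V$ in $B_2$ whose area measure $\mu$ satisfies
\begin{equation}\label{area}
\mu(B_2)\le\Lambda.
\end{equation}
Such a varifold has a second fundamental form $A$ almost everywhere \cite{Schatzle,Menne}, which is the usual one wherever $V$ is smooth. Whether \eqref{area} controls the integral of any positive power of $|A|$ has, to our knowledge, remained open, even for smooth embedded surfaces in $\R^3$. We answer this question with the optimal exponent.

\begin{theorem}\label{thm:main}
Let $V$ be a stationary integral $m$-varifold in $B_2\subset\R^{m+1}$ satisfying \eqref{area}. There is $C=C(m,\Lambda)$ such that
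\begin{equation}\label{weak}
\mu\big(B_1\cap\{|A|>\lambda\}\big)\le\frac C\lambda\qquad\text{for every }\lambda>0.
\end{equation}
In particular, $\int_{B_1}|A|^p\,d\mu\le C/(1-p)$ for every $p\in(0,1)$.
\end{theorem}

The known integral estimates require more than \eqref{area}. For surfaces, the Gauss--Bonnet formula bounds $\int|A|^2$ by area and genus; see \cite{Ilmanen}. Schoen--Simon--Yau \cite{SSY} assume stability. For area minimizing hypersurfaces, Cheeger--Naber \cite{CN2} bound $A$ in $L^p$ for $p<7$, and Naber--Valtorta \cite{NV} bound it in weak $L^7$. For general stationary integral varifolds there has been much recent progress on qualitative regularity. They are $C^\infty$-rectifiable \cite{BDF}, and according to the preprints \cite{OA1,OA2} they are smooth outside a set of dimension at most $m-1$. These statements say nothing about the size of $A$ on a hypersurface that is already smooth, and we do not use them. Theorem \ref{thm:main} is closer in kind to the $L^1$ Hessian bound for stationary harmonic maps, conjectured by Lin--Rivi\`ere \cite{LR} and recently proved in \cite{H1,H2}.

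Our argument has parallels with the work of Gianniotis \cite{G}, who derived integral curvature bounds for Type I Ricci flows from the \emph{quantitative stratification} of Cheeger--Naber \cite{CN1}. There, a bounded monotone quantity forces a solution to resemble a symmetric one at most points and scales. A covering argument bounds the volume of the exceptional set, and $\eps$-regularity turns this into a curvature estimate.

For minimal hypersurfaces the last step fails, because of multiplicity. A catenoid with a neck of size $h$ looks like a double plane at every scale much larger than $h$. The usual quantitative strata therefore miss the neck, although the curvature there is of order $1/h$. Moreover, \eqref{area} does not bound the number of necks. We need a stratification that detects a neck of any size, and a way to separate the sheets that the necks join.

We now describe how this is done.

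In Section \ref{sec:measure} we attach to $V$ a measure $\sigma$ that has the scaling of $\cH^{m-1}$ and mass at most $C(m)\Lambda^2$. A first consequence is the following estimate for the unit normal $\nu$.

\begin{theorem}\label{thm:tilt}
Under the assumptions of Theorem \ref{thm:main}, for $0<r\le1/100$,
\[
\int_{B_1}\int_{B_r(x)}\big(1-(\nu(x)\cdot\nu(y))^2\big)\,d\mu(y)\,d\mu(x)\le C(m)\Lambda^2r^{m+1}.
\]
\end{theorem}

In Section \ref{sec:strat} we show that $V$ is close to a union of parallel hyperplanes wherever $\sigma$ is small. Call $V$ \emph{$\eps$-laminar} in $B_s(z)$ if there are parallel hyperplanes $\Pi_1,\dots,\Pi_k$, with $k\ge0$ and repetitions allowed, such that
\[
\Big|\int\varphi\,d\mu-\sum_i\int_{\Pi_i}\varphi\,d\cH^m\Big|\le\eps\,|B_s|\,\|\nabla\varphi\|_\infty
\quad\text{for all }\varphi\in C^1_c(B_s(z)).
\]
Let $S_{\eps,r}$ be the set of $z\in B_1$ such that $V$ fails to be $\eps$-laminar in $B_s(z)$ for \emph{some} $s\in(0,r]$. In \cite{CN1,G,NV} a point belongs to a stratum only if symmetry fails at \emph{every} scale above $r$. Here one bad scale, however small, suffices.

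\begin{theorem}\label{thm:volume}
Under the assumptions of Theorem \ref{thm:main}, for every $\eps>0$ there is $C_\eps=C(m,\Lambda,\eps)$ such that, for $0<r\le1$, the set $S_{\eps,r}$ is covered by balls of radii $r_i\le C_\eps r$ with $\sum r_i^{m-1}\le C_\eps$. Moreover, $\mu(S_{\eps,r})\le C_\eps r$.
\end{theorem}

We then line up the approximating hyperplanes across all scales. Away from the necks this splits $V$ into sheets of multiplicity one, and we prove that $\sigma$ controls the first variation of each sheet. In Section \ref{sec:curv} we deduce an $\eps$-regularity theorem that holds outside a set of small measure, and from it Theorem \ref{thm:main}.

The decay in \eqref{weak} cannot be improved. Shrink Scherk's singly periodic surface by a factor $h$ and take its product with $\R^{m-2}$. The result is smooth and embedded, satisfies \eqref{area} uniformly in $h$, and has $\mu(B_1\cap\{|A|>c/h\})\ge ch$. In particular there is no $L^p$ bound for $p>1$. We do not decide whether a strong $L^1$ bound holds, and our method is restricted to codimension one.

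\section{An interaction measure for stationary varifolds}\label{sec:measure}

Throughout, $n=m+1$, and $\omega_m$ is the volume of the unit ball of $\R^m$. Constants $c,C>0$ depend only on $m$ and $\Lambda$, and further dependence is shown by a subscript. For a ball $B$ we put $\|F\|_B=|B|^{-1}\int_B|F|$. Fix a smooth radial function $\phi$ of integral one that is positive in $B_1$ and zero elsewhere. Put $\phi_\rho=\rho^{-n}\phi(\cdot/\rho)$, and write $F_\rho=F*\phi_\rho$ for a distribution $F$.

\subsection{Background.}
Let $V$ be a stationary integral $m$-varifold in an open subset of $\R^n$. Then $\mu=\theta\cH^m\res\spt\mu$, where $\theta$ is a positive integer almost everywhere. Define the positive semidefinite matrix valued measures
\[
N=\nu\otimes\nu\,\mu,\qquad T=(I-\nu\otimes\nu)\,\mu.
\]
Stationarity means $\dv T=0$. We use three known facts.
\begin{itemize}
\item The ratio $r^{-m}\mu(B_r(z))$ is nondecreasing in $r$, and is at least $\omega_m$ if $z\in\spt\mu$ \cite{Allard}.
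\item A sequence of stationary integral varifolds with locally bounded mass subconverges to a stationary integral varifold \cite{Allard}. In particular $\mu$, $N$ and $T$ converge weakly.
\item Countably many $C^2$ hypersurfaces cover $\mu$-almost all points, and the mean curvature of each vanishes $\mu$-almost everywhere on it \cite{Menne}. Their second fundamental forms define $A$.
\end{itemize}

We also use the basic theory of $BV$ functions \cite[Chapter 3]{AFP}. At $\cH^m$-almost every point, the blow-ups of $F\in BV_{\rm loc}$ converge in $L^1_{\rm loc}$ to a function with constant values $F^\pm$ on the two sides of a hyperplane. On sets that are $\sigma$-finite for $\cH^m$ we have $|DF|=|F^+-F^-|\,\cH^m$. If $u\in BV$ is integer valued, then $Du=\bn|Du|$ is concentrated on the rectifiable jump set of $u$, and the sets $E_j=\{u\ge j\}$ satisfy $D1_{E_j}=\bn|D1_{E_j}|$ and $\sum_j|D1_{E_j}|=|Du|$.

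\subsection{The potential.}
Let $\cC(\Lambda,O)$ be the class of pairs $(V,U)$, where $V$ is a stationary integral $m$-varifold in the open set $O$ and
\[
\mu(B_r(z))\le\Lambda r^m\quad\text{whenever }B_r(z)\subset O,\qquad\Delta U=\mu\quad\text{in }O.
\]
Locally, $U$ is the sum of a harmonic function and a Newtonian potential. The growth condition gives uniform H\"older bounds for the latter, so $U$ is continuous. Define
\[
W=\nabla^2U-N,\qquad\sigma^\rho=T_\rho:N_\rho+|W_\rho|^2.
\]
Since
\[
T_\rho:N_\rho\,(z)=\iint\phi_\rho(z-x)\phi_\rho(z-y)\big(1-(\nu(x)\cdot\nu(y))^2\big)\,d\mu(x)\,d\mu(y),
\]
we have $\sigma^\rho\ge|W_\rho|^2$ and
\begin{equation}\label{twopoint}
\iint_{B_{\rho/2}(z)\times B_{\rho/2}(z)}\big(1-(\nu(x)\cdot\nu(y))^2\big)\,d\mu\,d\mu\le C(m)\rho^{2n}\sigma^\rho(z).
\end{equation}

\begin{lemma}[The interaction measure]\label{lem:sigma}
Let $(V,U)\in\cC(\Lambda,O)$. Then $W\in L^2_{\rm loc}(O)$. As $\rho\to0$, the functions $\sigma^\rho$ converge weakly to a Radon measure $\sigma\ge|W|^2\,dz$, and
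\begin{equation}\label{sigma}
\int\varphi\,d\sigma=\int U\,\nabla^2\varphi:(dT+W\,dz)\qquad\text{for }\varphi\in C_c^\infty(O).
\end{equation}
\end{lemma}

\begin{proof}
The distribution $W$ is symmetric and trace free, and $\dv W=\nabla\mu-\dv N=\dv T=0$. Since $T_\rho+N_\rho$ is a multiple of the identity,
\[
(T_\rho+W_\rho):\nabla^2U_\rho=(T_\rho+W_\rho):(N_\rho+W_\rho)=\sigma^\rho.
\]
As $T_\rho+W_\rho$ is symmetric and divergence free, two integrations by parts give
\begin{equation}\label{sigmarho}
\int\varphi\,\sigma^\rho=\int U_\rho\,\nabla^2\varphi:(T_\rho+W_\rho).
\end{equation}
Take $\varphi=\chi^4$ for a cutoff function $\chi$, so that $|\nabla^2\varphi|\le C(\chi)\chi^2$. By Young's inequality the term containing $W_\rho$ can be absorbed on the left, and
\begin{equation}\label{apriori}
\int\chi^4\sigma^\rho\le C(m,\chi)\int_{\spt\chi}\big(|U_\rho|\mu_\rho+U_\rho^2\big).
\end{equation}
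Hence $W\in L^2_{\rm loc}$ and $W_\rho\to W$ in $L^2_{\rm loc}$. Since $U_\rho\to U$ locally uniformly, we may pass to the limit in \eqref{sigmarho}.
\end{proof}

Adding an affine function to $U$ changes neither $W$ nor $\sigma$. If we dilate $V$ by $1/r$ and replace $U$ by $r^{-1}U(r\,\cdot)$, then $\Lambda$ is unchanged, while $\mu$ and $\sigma$ become $r^{-m}\mu(r\,\cdot)$ and $r^{1-m}\sigma(r\,\cdot)$.

\begin{remark}
Lemma \ref{lem:sigma} is the local form of a monotonicity formula. On a flat torus, $\dv T=0$ gives $\hat N(k)k=\hat\mu(k)k$, so $|\hat N(k)|\ge|\hat\mu(k)|$ for $k\ne0$. By Plancherel's theorem, the integral of $1-(\nu(x)\cdot\nu(y))^2$ against the heat kernel and $\mu\otimes\mu$ is then nondecreasing in time. For smooth embedded $V$, the computation amounts to applying Reilly's formula on both sides of $V$, a device familiar from Choi--Wang \cite{CW}. It is also akin to Serre's compensated integrability \cite{Serre}. When $W=0$, $\sigma$ is twice the $2$-Hessian measure of $U$ in the sense of \cite{TW}.
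\end{remark}

\subsection{Proof of Theorem \ref{thm:tilt}.}\label{sub:top}
Given $V$ as in Theorem \ref{thm:main}, let $U$ be the Newtonian potential of $\mu\res B_{3/2}$. By monotonicity, $(V,U)\in\cC(C(m)\Lambda,B_{3/2})$ and $|U|\le C(m)\Lambda$. Thus \eqref{apriori} gives
\begin{equation}\label{total}
\int_{B_{5/4}}\sigma^\rho\le C(m)\Lambda^2\quad\text{for }\rho\le\tfrac1{10},\qquad\sigma(B_{5/4})\le C(m)\Lambda^2.
\end{equation}
Integrate \eqref{twopoint} with $\rho=4r$ over $z\in B_{5/4}$. Each pair $x\in B_1$, $y\in B_r(x)$ is counted for all $z\in B_r(x)$, and the theorem follows.\qed

\section{The quantitative stratification}\label{sec:strat}

\subsection{Almost laminar scales.}
The gradient of the potential of a family of parallel hyperplanes is a step function. We measure closeness to such a family through $\nabla U$. Put $q=\lfloor\Lambda/\omega_m\rfloor$.

\begin{definition}
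A \emph{staircase} with direction $e\in S^m$ is a function $v(z)=s(z\cdot e)$, where $s:\R\to\mathbb Z$ is nondecreasing and $\sup s-\inf s\le q$. It is an \emph{$\eps$-model} on a ball $B$ if $\|\nabla U-a-ve\|_B\le\eps$ for some $a\in\R^n$.
\end{definition}

If $v$ is an $\eps$-model with direction $e$ and $k\in\mathbb Z$, then $k\pm v$ is an $\eps$-model with direction $\pm e$. Taking divergences shows that $V$ is $\eps$-laminar in any ball that has an $\eps$-model.

\begin{lemma}[Quantitative rigidity]\label{lem:rigid}
For every $\eps>0$ there is $K=K(m,\Lambda,\eps)\ge1$ with the following property. If $(V,U)\in\cC(\Lambda,B_{Kr}(z))$ and $\sigma(B_{Kr}(z))\le K^{-1}r^{m-1}$, then there is an $\eps$-model on $B_r(z)$.
\end{lemma}

\begin{proof}
Otherwise, after rescaling, there are $(V_i,U_i)\in\cC(\Lambda,B_i)$ with $\sigma_i(B_i)\le1/i$ and no $\eps$-model on $B_1$. Along a subsequence $V_i$ converges to a stationary integral varifold $V$ in $\R^n$. Also $W_i\to0$ in $L^2_{\rm loc}$, so the measures $\nabla^2U_i=N_i+W_i$ are locally bounded. After subtracting affine functions we may assume $U_i\to U$ in $W^{1,1}_{\rm loc}$. The decomposition into a potential and a harmonic function shows that the convergence is also locally uniform. Hence $\nabla^2U=N$, so $U$ is convex, and \eqref{sigma} shows that the limit has $\sigma=0$.

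We claim that all subgradients of $U$ lie on one line. If not, three of them are affinely independent. Subtract a linear function so that their sum is zero, and write $z=(x,w)$, where $x$ lies in the $2$-plane that they span. There are then $b,b'>0$ such that
\[
U_\rho(x,w)\ge2b|x|-b',\qquad U_\rho(0,w)\le b'\qquad\text{for }|w|\le1,\ \rho\le1.
\]
For $|p|<b$, the function $U_\rho(x,w)-p\cdot x$ attains its minimum over $x$ in the disc $D=\{|x|\le2b'/b\}$. By the area formula, $\int_D\det\nabla_x^2U_\rho(x,w)\,dx\ge\pi b^2$. But $\sigma^\rho=(\Delta U_\rho)^2-|\nabla^2U_\rho|^2$ is twice the sum of the principal $2\times2$ minors of $\nabla^2U_\rho$, all of which are nonnegative. Integrating in $w$ contradicts $\sigma=0$.

Thus $\nabla U=a+s(z\cdot e)e$ with $s$ nondecreasing, and $\mu$ is the product of the measure $s'$ with Lebesgue measure on $e^\perp$. The density of $\mu$ is a positive integer almost everywhere, so $s'$ is a sum of integer point masses. Its total mass is at most $q$ by the growth condition. After adjusting $a$, the function $s(z\cdot e)$ is a staircase. It is an $\eps$-model for $U_i$ on $B_1$ when $i$ is large, a contradiction.
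\end{proof}

\subsection{Proof of Theorem \ref{thm:volume}.}
Take $U$ as in Section \ref{sub:top} and the corresponding $K$ from Lemma \ref{lem:rigid}. We may assume $r\le1/(4K)$. For each $z\in S_{\eps,r}$ there is $s\le r$ with $\sigma(B_{Ks}(z))>K^{-1}s^{m-1}$. By Vitali's lemma we can select disjoint balls of this kind whose fivefold enlargements cover $S_{\eps,r}$. By \eqref{total} their radii satisfy $\sum r_i^{m-1}\le C_\eps$, and so $\mu(S_{\eps,r})\le C\sum r_i^m\le C_\eps r$.\qed

\subsection{Lining up the models.}
Staircases are integer valued. As a result, errors do not accumulate when we match models from one scale to the next.

\begin{lemma}[Line-up lemma]\label{lem:line}
Let $c_0=6^{-n}/2$. For every $\eta>0$ there is $\eps=\eps(m,\Lambda,\eta)>0$ such that any two $\eps$-models $v,v'$ on a ball $B$ satisfy:
\begin{enumerate}
\item $\|v'-(k\pm v)\|_B\le\eta$ for some $k\in\mathbb Z$ and some choice of sign;
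\item if $\|v-v'\|_B\le c_0$, then $\|v-v'\|_{\frac23B}\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to additive integers, staircases form a compact set in $L^1(B)$. Arguing by contradiction, it suffices to prove both statements with $\eta=0$ when $ve-v'e'$ is constant on $B$. In that case either both functions are constant, or $e\otimes Dv=e'\otimes Dv'\ne0$ and $e'=\pm e$. So $v'=k\pm v$ on $B$, which is (1).

Assume $\|v-v'\|_B\le c_0$. With the plus sign we get $k=0$. With the minus sign, $|v-v'|\ge1$ wherever $v\ne k/2$. If this happens at a point of $\frac23B$, then by monotonicity it happens on a half-space meeting $\frac23B$. Such a half-space fills a fraction at least $6^{-n}>c_0$ of $B$, which is impossible.
\end{proof}

For a cube $P$ we write $\ell_P$ for its side length, and $aP$ for the open concentric cube of side $a\ell_P$.

\begin{lemma}[Covering lemma]\label{lem:cover}
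For every $0<\gamma\le\gamma_0(m,\Lambda)$ there are $C_\gamma\ge30$ and $R=R(m,\Lambda,\gamma)$ with the following property. Let $(V,U)\in\cC(\Lambda,B_R)$ satisfy $\sigma(B_R)\le1/R$. Then there are a countable family $\cP$ of cubes in $[-4,4]^n$, with $C_\gamma P\subset B_R$ for $P\in\cP$, and a function $u\in BV(B_4)$ with values in $\{0,\dots,q\}$, such that the following hold with $\Omega=\bigcup_{P\in\cP}3P$.
\begin{enumerate}
\item For every subfamily $\cP'\subset\cP$,
\[
\sum_{P\in\cP'}\ell_P^{m-1}\le C_\gamma\,\sigma\Big(\bigcup_{P\in\cP'}C_\gamma P\Big).
\]
\item For $z\in B_3\setminus\Omega$ and $0<r\le1$ there is a staircase $v$, with a direction $e=e(z,r)$, such that
\[
v(w-\gamma re)\le u(w)\le v(w+\gamma re)\quad\text{for almost every }w\in B_r(z).
\]
\item On $B_3\setminus\Omega$ we have $|Du|=\mu$, and $\bn=\pm\nu$ almost everywhere.
\item $(\mu+|Du|)\res(\Omega\cap B_4)\le\sum_{P\in\cP}\tau_P$, where $\tau_P$ is a measure concentrated on $3P$ of mass at most $C\ell_P^m$.
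\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\eta>0$ with $80n(3\eta)^{1/n}=\gamma/4$. Choose $\eps\le\gamma$ so small that Lemma \ref{lem:line} applies to $2^n\eps$-models, and let $K$ be given by Lemma \ref{lem:rigid}. We use the half-open dyadic cubes of side at most $8$ in the grid containing $Q_0=[-4,4)^n$. Let $B_Q$ be the ball of radius $4n\ell_Q$ concentric with $Q$, and let $\hat Q$ be the parent of $Q$.

\emph{Step 1: the cubes.} Call $Q$ \emph{heavy} if $\sigma(Q\cap B_R)>\eps_1\ell_Q^{m-1}$. Call $Q\subset Q_0$ \emph{bad} if a heavy cube of the same size meets $20KB_Q$. For $\eps_1=\eps_1(m,K)$ small and $R$ large, $Q_0$ is not bad, and Lemma \ref{lem:rigid} gives an $\eps$-model on $20B_Q$ whenever $Q\subset Q_0$ is not bad. Let $\cP$ consist of the maximal bad cubes. Call $Q\subset Q_0$ \emph{good} if it is not contained in a member of $\cP$.

For $P\in\cP$ choose a heavy cube $P^\sharp$ of the same size meeting $20KB_P$. No ancestor of $P^\sharp$ is heavy, since the corresponding ancestor of $P$ would then be bad. So any two of the cubes $P^\sharp$ are equal or disjoint, and each arises from at most $C_\gamma$ cubes $P$. This proves (1).

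\emph{Step 2: the models.} Call two good cubes of side $\ell$ \emph{neighbours} if their centres are at distance at most $4n\ell$. Choose an $\eps$-model $v_{Q_0}$ on $20B_{Q_0}$ with values in $\{0,\dots,q\}$. By Lemma \ref{lem:line}(1) we can choose inductively, for every other good $Q$, an $\eps$-model $v_Q$ on $20B_Q$ with
\begin{equation}\label{parent}
\|v_Q-v_{\hat Q}\|_{20B_Q}\le\eta.
\end{equation}
We claim that
\begin{equation}\label{neighbour}
\|v_Q-v_{Q'}\|_{10B_Q}\le\eta\qquad\text{whenever $Q,Q'$ are neighbours.}
\end{equation}
This is trivial at the top scale. If $Q,Q'$ are neighbours then so are their parents, and $15B_Q\subset20B_{Q'}\cap10B_{\hat Q}$. By \eqref{parent} and induction, $\|v_Q-v_{Q'}\|_{15B_Q}\le C(m)\eta\le c_0$. Lemma \ref{lem:line}(2) now gives \eqref{neighbour}.

Let $v$ be $v_{\hat Q}$ or the model of a neighbour of $Q$. For $w\in B_Q$, the value $v_Q(w)$ lies between the infimum and the supremum of $v$ on $B_{\gamma\ell_Q/4}(w)$. Otherwise $|v_Q-v|\ge1$ on half of that ball, contrary to \eqref{parent} or \eqref{neighbour}. Iterating and summing the radii gives
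\begin{equation}\label{sandwich}
\inf_{B_{\gamma\ell_Q/2}(w)}v_Q\le v_{Q''}(w)\le\sup_{B_{\gamma\ell_Q/2}(w)}v_Q
\end{equation}
whenever $w\in Q''$ and $Q''$ is a good cube contained in a neighbour of $Q$.

\emph{Step 3: the function $u$.} Partition $Q_0$ into the good cubes $Q$ of side $2^{-k}$ and the cubes $P\in\cP$ of side at least $2^{-k}$. Define $u^k=v_Q$ on the former and $u^k=v_{\hat P}$ on the latter. By \eqref{sandwich}, $0\le u^k\le q$.

On the closures of the cubes $P$ of this partition, $|Du^k|$ is bounded by the sum of the measures
\[
\tau'_P=q\,\cH^m\res\partial P+|Dv_{\hat P}|\res\operatorname{int}P,
\]
each of mass at most $C\ell_P^m$. By \eqref{sandwich}, the rest of $|Du^k|$ is carried by the closures of those good $Q$ for which $v_Q$ is not constant on $B_Q$. For such $Q$ we have $\inf_a\|\nabla U-a\|_{2B_Q}\ge c-10^n\eps$, so the Poincar\'e inequality gives
\[
|Du^k|(\overline Q)\le C\ell_Q^m\le C|\nabla^2U|(2B_Q).
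\]
The balls $2B_Q$ have bounded overlap. Hence a subsequence of $u^k$ converges in $L^1(B_4)$ to an integer valued $u\in BV(B_4)$ with $|Du|\le C|\nabla^2U|+\sum\tau'_P$. Now $|\nabla^2U|\le\mu+|W|\,dz$, and $|Du|$ is singular with respect to Lebesgue measure. Thus $|Du|\le C\mu+\sum\tau'_P$, and (4) holds with $\tau_P=C\mu\res3P+\tau'_P$.

Let $z\in B_3\setminus\Omega$ and $r\le1$, and let $Q\ni z$ have side $\ell\in(r,2r]$. Every cube of side $\ell$ meeting $B_r(z)$ is good, since otherwise it lies in some $P\in\cP$ with $z\in3P$. These cubes are neighbours of $Q$. So \eqref{sandwich} gives (2) with $v=v_Q$.

In particular $\|u-v_Q\|_{B_r(z)}\le C\gamma$, and so $\|\nabla U-a-ue\|_{B_r(z)}\le C\gamma$ for some $a\in\R^n$ and $e\in S^m$. At $\cH^m$-almost every $z\in B_3\setminus\Omega$, both $u$ and $\nabla U$ have blow-up limits, and the same hyperplane serves for both. Letting $r\to0$, we find that $|u^+-u^-|$ and $|(\nabla U)^+-(\nabla U)^-|$ differ by at most $C\gamma<1$. Since $\nabla^2U=N+W$, the second number is $\theta$ on $\spt\mu$ and zero elsewhere. Both numbers are integers, so they are equal. This proves (3).
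\end{proof}

\subsection{The sheets.}
In the setting of Lemma \ref{lem:cover}, put $E_j=\{u\ge j\}$ and $p_j=|D1_{E_j}|$ for $1\le j\le q$. Thus $\sum_jp_j=\mu$ on $B_3\setminus\Omega$.

Call a set $E$ \emph{$(\beta,e)$-flat} in $B_s(x)$ if, within $B_s(x)$ and up to null sets,
\[
\{w:(w-x)\cdot e>\beta s\}\subset E\subset\{w:(w-x)\cdot e>-\beta s\}.
\]
We record three simple facts.
\begin{enumerate}
\item[(F1)] If $E$ is $(\beta,e)$-flat and $(\beta,e')$-flat in the same ball, then $|e-e'|\le4\beta$. To see this, consider points near $x+\frac s2\frac{e-e'}{|e-e'|}$.
\item[(F2)] If $E_j$ is $(\beta,e)$-flat in $B_s(x)$ and $\beta\le\beta_0(m)$, then $\int_{B_s(x)}|\bn\cdot e|\,dp_j\ge cs^m$. Indeed, comparison with a half-space gives $\partial_e(1_{E_j})_s(x)\ge c/s$.
\item[(F3)] If $x\in B_3\cap\spt p_j\setminus\Omega$ and $s\le1$, then $E_j$ is $(2\gamma,e(x,s))$-flat in $B_s(x)$. This follows from Lemma \ref{lem:cover}(2).
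\end{enumerate}
The next lemma says that a sheet rarely turns upside down. Its constant does not depend on $\gamma$.

\begin{lemma}[Orientation]\label{lem:orient}
Let $z\in B_2\setminus\Omega$ and $r\le1$, and let $e\in S^m$ satisfy $e\cdot e(z,r)\ge0$. If $\gamma$ is small, then for each $j$
\[
\int_{B_{r/2}(z)}|\bn-e|^2\,dp_j\le C\int_{B_r(z)}\big(1-(\bn\cdot e)^2\big)\,dp_j+Cp_j(\Omega\cap B_r(z)).
\]
\end{lemma}

\begin{proof}
Where $\bn\cdot e\ge-\frac12$ we have $|\bn-e|^2\le4(1-(\bn\cdot e)^2)$. It remains to bound $p_j(F)$, where $F$ is the set of points of the reduced boundary of $E_j$ in $B_{r/2}(z)\setminus\Omega$ at which $\bn\cdot e<-\frac12$.

Let $x\in F$. Put $s_i=2^{-i}r$, $e_1=e(z,r)$, and $e_i=e(x,s_i)$ for $i\ge2$. By Lemma \ref{lem:cover}(2), $E_j$ is $(4\gamma,e_i)$-flat in $B_{s_i}(x)$ for all $i\ge1$. By (F1), $|e_i-e_{i+1}|\le C\gamma$. Since $E_j$ blows up to a half-space at $x$, also $|e_i-\bn(x)|\le C\gamma$ for large $i$. The sequence $e_i\cdot e$ starts nonnegative and is eventually negative, so $|e_i\cdot e|\le C\gamma$ for some $i$.

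With $s=s_i$, the set $E_j$ is therefore $(C\gamma,e')$-flat in $B_s(x)$ for some $e'\perp e$. By (F2), $\int_{B_s(x)}|\bn\cdot e'|\,dp_j\ge cs^m$. Since $p_j(B_s(x)\setminus\Omega)\le\Lambda s^m$, the Cauchy--Schwarz inequality gives
\[
\int_{B_s(x)}\big(1-(\bn\cdot e)^2\big)\,dp_j+p_j(\Omega\cap B_s(x))\ge cs^m\ge c\,p_j(F\cap B_{5s}(x)).
\]
Vitali's covering lemma completes the proof.
\end{proof}

A single sheet need not be stationary: it has corners where $V$ crosses itself. We bound its first variation
\[
\delta p_j(X)=\int(I-\bn\otimes\bn):\nabla X\,dp_j
\]
by a commutator argument in the spirit of \cite{DL,CET}.

\begin{lemma}[First variation of a sheet]\label{lem:variation}
Let $D\subset B_1$ be a ball and $\cP(D)=\{P\in\cP:20P\cap D\ne\emptyset\}$. For $X\in C_c^1(D;\R^n)$,
\[
|\delta p_j(X)|\le C\|X\|_\infty\Big(\sigma(D)+\sum_{\cP(D)}\ell_P^{m-1}\Big)+C\|\nabla X\|_\infty\sum_{\cP(D)}\ell_P^m.
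\]
\end{lemma}

\begin{proof}
Call the two sums $a$ and $b$, respectively. Let $\rho$ be so small that $B_{10\rho}(z)\subset D$ for $z\in\spt X$. Choose functions $0\le\zeta_P\le1$ that vanish on $15P$, equal $1$ outside $20P$, and satisfy $|\nabla\zeta_P|\le C/\ell_P$. Let $\zeta$ be the minimum of $1$ and the finitely many $\zeta_P$ with $P\in\cP(D)$ and $\ell_P\ge\rho$. Then
\begin{equation}\label{zeta}
\int|\nabla\zeta|\,\mu_\rho\le Ca,\qquad\int(1-\zeta)\,\mu_\rho\le Cb.
\end{equation}
Let $\tau$ be the sum of the $\tau_P$ with $P\in\cP(D)$ and $\ell_P<\rho$. Its mass is at most $C\rho a$.

Let $\psi=\Psi'$, where $\Psi$ is a translate of a fixed smooth function, equal to $0$ on $(-\infty,j-1]$ and to $1$ on $[j,\infty)$. Testing $\dv T_\rho=0$ with $\zeta\psi(u_\rho)X$ gives
\begin{equation}\label{test}
\Big|\int\zeta\,\psi(u_\rho)\,T_\rho:\nabla X\Big|\le C\|X\|_\infty\Big(a+\int_{\spt X}\zeta\,|T_\rho\nabla u_\rho|\Big).
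\end{equation}

\emph{The right side.} We claim that if $z\in\spt X$ and $\zeta(z)>0$, then
\begin{equation}\label{commutator}
|T_\rho\nabla u_\rho|(z)\le C\sigma^{10\rho}(z)+C\rho^{-n-1}\tau(B_{5\rho}(z)).
\end{equation}
For such $z$ we have $(\mu+|Du|)\res\Omega\le\tau$ on $B_{5\rho}(z)$. Put $\mu'=\mu\res(B_3\setminus\Omega)$. Since $\mu_\rho$ and $|\nabla u_\rho|$ are at most $C/\rho$, we may replace $T$ by $(I-\bn\otimes\bn)\mu'$ and $Du$ by $\bn\mu'$, with an error bounded by the last term of \eqref{commutator}. If $\mu'(B_\rho(z))=0$ we are done. Otherwise, symmetrizing in $x$ and $y$, what remains is
\[
\frac12\iint\phi_\rho(z-x)\phi_\rho(z-y)\big(1-\bn(x)\cdot\bn(y)\big)\big(\bn(x)+\bn(y)\big)\,d\mu'(x)\,d\mu'(y).
\]
For any $e\in S^m$, the norm of this vector is at most
\begin{equation}\label{remain}
C\rho^{-n-1}\int_{B_\rho(z)}|\bn-e|^2\,d\mu'.
\end{equation}
Pick $z'\in B_\rho(z)\cap\spt\mu\setminus\Omega$ and let $B'=B_{4\rho}(z')\subset B_{5\rho}(z)$. Since $\mu(B')\ge c\rho^m$, by \eqref{twopoint} there is $y\in B'$ such that $e=\pm\nu(y)$ satisfies
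\[
\int_{B'}\big(1-(\nu\cdot e)^2\big)\,d\mu\le C\rho^{n+1}\sigma^{10\rho}(z).
\]
Choose the sign so that $e\cdot e(z',4\rho)\ge0$. Summing Lemma \ref{lem:orient} over all the sheets bounds \eqref{remain} by the right side of \eqref{commutator}. This proves the claim. Integrating it, the right side of \eqref{test} has upper limit at most $C\|X\|_\infty(\sigma(D)+a)$ as $\rho\to0$.

\emph{The left side.} By \eqref{zeta} and Lemma \ref{lem:cover}(3),(4), we may replace $\zeta$ by $1$ and $T$ by $(I-\bn\otimes\bn)|Du|$, with an error at most $Cb\|\nabla X\|_\infty$. It remains to show that
\[
\psi(u_\rho)\,(g|Du|)_\rho\rightharpoonup g\,p_j
\]
for every bounded Borel function $g$. We know that $\psi(u_\rho)\nabla u_\rho=\nabla\Psi(u_\rho)\rightharpoonup D1_{E_j}$. Hence $\psi(u_\rho)(Y\cdot Du)_\rho\rightharpoonup Y\cdot D1_{E_j}$ for continuous vector fields $Y$. Both sides have mass at most $C\int|Y|\,d|Du|$, so the same holds for all $Y\in L^1(|Du|)$. Take $Y=g\bn$.
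\end{proof}

\section{Curvature estimates}\label{sec:curv}

Put $r_0=10^{-6}$. The following statement takes the place of $\eps$-regularity.

\begin{theorem}[$\eps$-regularity in measure]\label{thm:eps}
There are $R$ and $C$, depending only on $m$ and $\Lambda$, such that every $(V,U)\in\cC(\Lambda,B_R)$ satisfies
\[
\mu\big(B_{r_0}\cap\{|A|>C\}\big)\le C\sigma(B_R).
\]
\end{theorem}

We will fix $\gamma$ small in terms of $m$ and $\Lambda$ and take $R$ from Lemma \ref{lem:cover}. The theorem is trivial if $\sigma(B_R)>1/R$, so we assume the contrary and use the sheets constructed above. Until $\gamma$ is fixed, $c$ and $C$ do not depend on it. We write $D_s$ for the ball of radius $s$ about the origin of $\R^m$.

\subsection{Excess decay.}
For $\delta>0$ consider the compact set
\[
G=\{z\in\overline{B}_{5r_0}:\ \sigma(B_s(z)\cap B_R)\le\delta s^m\text{ for all }s>0\}.
\]
By Vitali's lemma,
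\begin{equation}\label{maximal}
\mu(B_{5r_0}\setminus G)\le C\delta^{-1}\sigma(B_R).
\end{equation}

Let $z\in G$, $r\le1/2$ and $P\in\cP(B_r(z))$. If $\ell_P>r$, then Lemma \ref{lem:cover}(1), applied to $P$ alone, gives $\ell_P^{m-1}\le C_\gamma\delta\ell_P^m$. This is impossible for small $\delta$. Hence $\ell_P\le r$, and letting $r\to0$ shows that $z\notin\Omega$. The same lemma now gives $\sum_{\cP(B_r(z))}\ell_P^{m-1}\le C_\gamma\delta r^m$. By Lemmas \ref{lem:cover}(4) and \ref{lem:variation} we can fix $\delta=\delta(m,\Lambda,\gamma)$ so that
\begin{equation}\label{good}
p_j(\Omega\cap B_r(z))\le\gamma^2r^{m+1},\qquad|\delta p_j(X)|\le\gamma^2r^{m+1}\|\nabla X\|_\infty
\end{equation}
for all $z\in G$, $r\le1/2$ and $X\in C^1_c(B_r(z);\R^n)$.

Fix $j$, and put $E=E_j$, $p=p_j$ and $G_j=G\cap\spt p$. For $z\in G_j$ and $r\le1/2$, (F2), (F3) and \eqref{good} give
\begin{equation}\label{ahlfors}
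cr^m\le p(B_r(z))\le Cr^m.
\end{equation}
Comparing this with \eqref{good} for small $r$ shows that $G_j\subset\spt\mu$. Define
\[
\cE(z,r)=\min_{e\in S^m}r^{-m}\int_{B_r(z)}|\bn-e|^2\,dp,
\]
and let $e_r(z)$ attain the minimum.

Let $\Pi$ be a hyperplane meeting $B_r(z)$. Let $e$ be a unit normal of $\Pi$ with $e\cdot e(z,r/2)\ge0$, and let $y$ be the corresponding signed distance to $\Pi$. Take $X=\chi^2ye$ in \eqref{good}, where $\chi$ is a cutoff function in $B_r(z)$ equal to $1$ on $B_{r/2}(z)$. The integrand of $\delta p(X)$ is $\chi^2|e^\top|^2+2\chi y\nabla\chi\cdot e^\top$, where $e^\top=e-(e\cdot\bn)\bn$. Young's inequality and Lemma \ref{lem:orient} give
\begin{equation}\label{cacc}
r^{-m}\int_{B_{r/4}(z)}|\bn-e|^2\,dp\le Cr^{-m-2}\int_{B_r(z)}\dist(\cdot,\Pi)^2\,dp+C\gamma^2r.
\end{equation}
Apply this at radius $4r$ to the hyperplane given by (F3). Together with \eqref{ahlfors} it shows that, for $z\in G_j$ and $r\le1/8$,
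\begin{equation}\label{start}
\cE(z,r)\le C\gamma^2,\qquad E\text{ is $(C\gamma,e_r(z))$-flat in }B_r(z).
\end{equation}

The next two lemmas follow the scheme of De Giorgi and Allard \cite{Allard}. We need the error in the approximation to be linear in the excess.

\begin{lemma}[Harmonic approximation]\label{lem:harm}
Let $z\in G_j$, $r\le1/8$ and $\cE'=\cE(z,r)+\gamma^2r$. Rescale $B_r(z)$ to $B_1$, and use coordinates $(x,y)\in\R^m\times\R$ in which $e_r(z)$ points upwards. Let $Z=D_{1/2}\times(-\frac12,\frac12)$. There is a harmonic function $h$ on $D_{1/2}$ such that
\[
\big|Z\cap(E\,\triangle\,\{y>h(x)\})\big|\le C\cE',
\]
and on $D_{1/4}$ we have $|h|\le C\gamma$ and $|\nabla h|+|\nabla^2h|\le C\sqrt{\cE'}$.
\end{lemma}

\begin{proof}
Write $\bn=(\bn_x,\bn_y)$, so that $\int_Z(1-\bn_y)\,dp\le\cE'$. Define
\[
f(x)=\frac12-\int_{-1/2}^{1/2}1_E(x,y)\,dy.
\]
By \eqref{start}, $|f|\le C\gamma$, and $|y|\le C\gamma$ on $Z\cap\spt p$. For $\varphi\in C_c^\infty(D_{1/2})$, let $X$ be the vertical vector field with component $\varphi(x)$, cut off in the region $|y|>1/4$. Then
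\[
\int f\Delta\varphi=\int_Z\bn_x\cdot\nabla\varphi\,dp=\int_Z(1-\bn_y)\,\bn_x\cdot\nabla\varphi\,dp-\delta p(X).
\]
By \eqref{good} this is at most $C\cE'\|\nabla\varphi\|_\infty$ in absolute value. By the Hahn--Banach theorem, $\Delta f$ is the divergence of a vector measure of mass at most $C\cE'$. Convolving that measure with the gradient of the fundamental solution and subtracting from $f$, we obtain a harmonic $h$ with $\|f-h\|_{L^1(D_{1/2})}\le C\cE'$. Also $|Df|(D_{1/2})\le\int_Z|\bn_x|\,dp\le C\sqrt{\cE'}$. The bounds on $h$ follow from the Poincar\'e inequality and interior estimates.

Almost every vertical slice of $1_E$ in $Z$ either equals $1_{\{y>f(x)\}}$ or has a downward jump. The negative part of $D_y1_E=\bn_y\,p$ has mass at most $\cE'$ in $Z$. So $|Z\cap(E\,\triangle\,\{y>f\})|\le\cE'$, and the lemma follows.
\end{proof}

\begin{lemma}[Decay]\label{lem:decay}
If $\gamma$ is small, then $\cE(z,r)\le C\gamma^2r$ for all $z\in G_j$ and $r\le1/8$.
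\end{lemma}

\begin{proof}
Use the notation of Lemma \ref{lem:harm} and let $Z'=D_{1/4}\times(-\frac12,\frac12)$. Integration by parts in $y$ gives
\[
\int_{Z'}(y-h)^2\,\bn_y\,dp=2\int_{Z'\cap(E\triangle\{y>h\})}|y-h|\le C\gamma\cE'.
\]
Hence $\int_{Z'}(y-h)^2\,dp\le C\gamma\cE'$. Let $\vartheta\le1/16$, and let $\Pi$ be the tangent hyperplane to the graph of $h$ at $x=0$. It meets $B_{4\vartheta}$ if $C\gamma<\vartheta$, and $\dist(\cdot,\Pi)\le|y-h|+C\vartheta^2\sqrt{\cE'}$ on that ball. By \eqref{cacc} and \eqref{ahlfors},
\[
\cE(z,\vartheta r)\le C\big(\vartheta^2+\gamma\vartheta^{-m-2}\big)\cE'+C\gamma^2\vartheta r.
\]
Choose $\vartheta=\vartheta(m,\Lambda)$, and then $\gamma$, so small that the coefficient of $\cE'$ is at most $\vartheta/2$. Then
\[
\frac{\cE(z,\vartheta r)}{\vartheta r}\le\frac12\,\frac{\cE(z,r)}r+C\gamma^2.
\]
Iterate, starting from \eqref{start} for $r\in[\vartheta/8,1/8]$.
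\end{proof}

\subsection{Smoothing a sheet.}
Suppose that $G_j$ contains a point $z_0\in B_{r_0}$, and put $e_*=e_{1/8}(z_0)$. By \eqref{start} and (F1), $|e_{1/16}(z)-e_*|\le C\gamma$ for every $z\in G_j$. By Lemma \ref{lem:decay} and \eqref{ahlfors}, $|e_r(z)-e_s(z)|\le C\gamma\sqrt r$ for $r/2\le s\le r\le1/8$. Summing over dyadic scales, we obtain for all $z\in G_j$ and $r\le1/8$
\begin{equation}\label{fixed}
|e_r(z)-e_*|\le C\gamma,\qquad E\text{ is $(C\gamma,e_*)$-flat in }B_r(z).
\end{equation}
Let $\pi$ be the projection onto $e_*^\perp\cong\R^m$. By \eqref{fixed}, $G_j$ lies on the graph of a $C\gamma$-Lipschitz function $f_0:\R^m\to\R$.

\begin{lemma}\label{lem:smooth}
If $\gamma$ is small, there is $f\in W^{2,2}(D_{3r_0})$ with $f=f_0$ on $D_{3r_0}\cap\pi(G_j)$ and $|\nabla f|\le C\gamma$, whose graph has mean curvature $|H|\le1$.
\end{lemma}

\begin{proof}
We mollify $E$ at a scale comparable to the distance from $G_j$, as in a Whitney extension. Put $\Phi(w,t)=(1_E*\phi_t)(w)-\frac12$. For $\xi\in\R^m$ put
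\[
\Gamma(\xi,s)=\int_{-s}^\infty\phi(\xi,y)\,dy,\qquad\Xi(s)=\int\Gamma(\xi,s)\,d\xi-\frac12.
\]
The function $\Xi$ is smooth and odd, with $\Xi'>0$ on $(-1,1)$.

\emph{Step 1.} In the coordinates of Lemma \ref{lem:harm}, we claim that
\begin{equation}\label{Phi}
\Big\|\Phi(w,t)-\Xi\Big(\frac{y-h(x)}t\Big)\Big\|_{C^2}\le C\cE'
\end{equation}
on the region where $\frac1{200}\le t\le\frac1{10}$ and $|w|\le t/2$, with $w=(x,y)$. By that lemma we may replace $E$ by $\{y>h\}$. For this set,
\[
\Phi+\frac12=\int\Gamma(\xi,s-k)\,d\xi,\qquad s=\frac{y-h(x)}t,\qquad k=\frac{h(x+t\xi)-h(x)}t.
\]
For $|\xi|\le1$ we have $\|k\|_{C^2}\le C\sqrt{\cE'}$. Thus $\Gamma(\xi,s-k)=\Gamma(\xi,s)-\phi(\xi,s)k$, up to an error of $C^2$ norm at most $C\cE'$. Since $\phi$ is radial in $\xi$ and $h$ is harmonic, $\int\phi(\xi,s)k\,d\xi=0$. This proves \eqref{Phi}.

\emph{Step 2.} For $0<\beta<r_0$ let $d=\beta+\dist(\cdot,\pi(G_j))$ on $\R^m$. A partition of unity gives a smooth function $\tilde d$ with $d/2\le\tilde d\le2d$, $|\nabla\tilde d|\le C$ and $|\nabla^2\tilde d|\le C/d$. Put $t(w)=50\,\tilde d(\pi w)$ and, where it is defined,
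\[
F(w)=t(w)\,\Xi^{-1}\big(\Phi(w,t(w))\big).
\]
Given $x_0\in D_{4r_0}$, let $d_0=d(x_0)$ and $r=2000d_0<1/8$. Choose $z\in G_j$ with $|\pi z-x_0|\le d_0$. On the cylinder
\[
Z(x_0)=\{w:\ |\pi w-x_0|<d_0/2,\ |w\cdot e_*-f_0(x_0)|<4d_0\}
\]
we have $r/200\le t\le r/10$ and $|w-z|\le6d_0\le t/2$. In the rescaled coordinates of Lemma \ref{lem:harm} for $B_r(z)$, \eqref{Phi} therefore shows that $F$ is defined on $Z(x_0)$, where
\[
\|F-(y-h(x))\|_{C^2}\le C\cE'.
\]
Since $\Delta h=0$ and $|\nabla h|+|\nabla^2h|\le C\sqrt{\cE'}$, the level set $\{F=0\}$ has mean curvature at most $C\cE'$ in these coordinates. In the original ones its mean curvature is at most $C\cE'/r\le C\gamma^2\le1$, by Lemma \ref{lem:decay}.

By \eqref{fixed} we also have $|\nabla F-e_*|\le C\gamma$ and $|F(w)-(w-z)\cdot e_*|\le C\gamma d_0$ on $Z(x_0)$. So $\{F=0\}\cap Z(x_0)$ is a smooth graph of slope at most $C\gamma$, lying within $C\gamma d_0$ of the graph of $f_0$. Above a point $x$, it gives the only zero of $F$ within distance $d(x)$ of $f_0(x)$. These local graphs therefore agree, and define a smooth function $f_\beta$ on $D_{4r_0}$ with $|f_\beta-f_0|\le d$.

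\emph{Step 3.} If $a$ is a matrix field with $|a-I|\le1/2$ and $D'\Subset D$ are concentric balls, then
\begin{equation}\label{W22}
\|\nabla^2v\|_{L^2(D')}\le C(D',D)\big(\|a:\nabla^2v\|_{L^2(D)}+\|v\|_{W^{1,2}(D)}\big)
\end{equation}
for $v\in W^{2,2}(D)$. This follows by applying $\|\nabla^2\cdot\|_{L^2}=\|\Delta\cdot\|_{L^2}$ to a cutoff of $v$. Since $|\nabla f_\beta|\le C\gamma$, it applies to the mean curvature equation of $f_\beta$. So $f_\beta$ is bounded in $W^{2,2}(D_{3r_0})$, and a subsequential limit as $\beta\to0$ has the required properties.
\end{proof}

\subsection{Regularity estimates.}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Fix $\gamma$ so that the preceding lemmas hold. Then $\gamma$, $R$ and $\delta$ depend only on $m$ and $\Lambda$. Since $G\cap\Omega=\emptyset$, the sets $G_j$ cover $\mu$-almost all of $G$. In view of \eqref{maximal}, it suffices to estimate $\mu(G_j\cap B_{r_0}\cap\{|A|>C\})$ for each $j$ such that $G_j$ meets $B_{r_0}$.

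Let $f$ and $H$ be given by Lemma \ref{lem:smooth}. On $G_j\subset\spt\mu$ the measures $\mu$ and $\cH^m$ are comparable. The first and second derivatives of two $W^{2,2}$ functions agree almost everywhere on the set where the functions agree. Comparing the graph of $f$ with the $C^2$ hypersurfaces that define $A$, we find that
\begin{equation}\label{local}
H=0\quad\text{and}\quad|A|\le|\nabla^2f|\qquad\text{almost everywhere over }D_{3r_0}\cap\pi(G_j).
\end{equation}

By \eqref{fixed} at $z_0$, the function $1_E$ equals $0$ near the bottom and $1$ near the top of the cylinder $D_{4r_0}\times(-3r_0,3r_0)\subset B_{5r_0}$. So $\pi$ pushes the restriction of $(\bn\cdot e_*)\,p$ to this cylinder forward to Lebesgue measure. With \eqref{local}, \eqref{maximal} and Lemma \ref{lem:cover}, this gives
\begin{equation}\label{H}
\begin{split}
\int_{D_{3r_0}}H^2&\le|D_{4r_0}\setminus\pi(G_j)|\le p(B_{5r_0}\setminus G)\\
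&\le\mu(B_{5r_0}\setminus G)+C\sum_{P\in\cP}\ell_P^m\le C\sigma(B_R).
\end{split}
\end{equation}

Fix a smooth uniformly convex function $L$ on $\R^m$, with bounded second and third derivatives, such that $L(\xi)=\sqrt{1+|\xi|^2}$ for $|\xi|\le1$. Then $\dv DL(\nabla f)=H$. Let $g$ minimize $\int_{D_{3r_0}}L(\nabla g)$ with the boundary values of $f$. Testing the difference of the two equations with $f-g$ gives $\|f-g\|_{W^{1,2}}\le C\|H\|_{L^2}$. The De Giorgi--Nash and Schauder estimates give $|\nabla^2g|\le C_0(m)$ on $D_{2r_0}$. There
\[
D^2L(\nabla f):\nabla^2(f-g)=H+\big(D^2L(\nabla g)-D^2L(\nabla f)\big):\nabla^2g,
\]
and the right side has $L^2$ norm at most $C\|H\|_{L^2}$. By \eqref{W22} and \eqref{H},
\[
\big|D_{r_0}\cap\{|\nabla^2f|>C_0+1\}\big|\le\int_{D_{r_0}}|\nabla^2(f-g)|^2\le C\sigma(B_R).
\]
Together with \eqref{local}, this is the required estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
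Take $U$ as in Section \ref{sub:top}, and the corresponding $R$ and $C$ from Theorem \ref{thm:eps}. For $z\in B_1$ and $s\le1/(4R)$, rescaling gives
\[
\mu\big(B_{r_0s}(z)\cap\{|A|>C/s\}\big)\le Cs\,\sigma(B_{Rs}(z)).
\]
Sum over a maximal $r_0s$-separated subset of $B_1$. The balls $B_{Rs}(z)$ lie in $B_{5/4}$ and have bounded overlap, so \eqref{total} yields \eqref{weak} for $\lambda=C/s\ge4RC$. For smaller $\lambda$ it follows from \eqref{area}. Finally, for $0<p<1$,
\[
\int_{B_1}|A|^p\,d\mu\le\Lambda+Cp\int_1^\infty\lambda^{p-2}\,d\lambda\le\frac C{1-p}.\qedhere
\]
\end{proof}

\begin{remark}
Let $M$ be a closed immersed minimal hypersurface of the round sphere $S^{m+1}$, with volume at most $\Lambda$. Applying Theorem \ref{thm:main} to the cone over $M$ shows that $\{|A|>\lambda\}\subset M$ has volume at most $C(m,\Lambda)/\lambda$. For a minimal surface in $S^3$ with Gauss curvature $K$, it follows that $\int_M|K|^p\le C(\Lambda,p)$ for $0<p<1/2$, whatever the genus.
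\end{remark}

\end{document}
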